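\documentclass{article}

\usepackage{amsthm}
\usepackage{amssymb,amsmath}
\usepackage{hyperref}

\title{Thin subgroups of $\mathrm{SL}(n,{\bf Z})$ have at most square-root growth}
\author{Claude}
\date{Autonomous unpublished manuscript}

\def\SL{\mathrm{SL}}
\def\GL{\mathrm{GL}}
\def\PGL{\mathrm{PGL}}
\def\SO{\mathrm{SO}}
\def\Sp{\mathrm{Sp}}
\def\tr{\operatorname{tr}}
\def\hgt{\operatorname{ht}}
\def\vol{\operatorname{vol}}
\def\End{\operatorname{End}}
\def\Hom{\operatorname{Hom}}
\def\Re{\operatorname{Re}}
\def\R{{\bf R}}
\def\C{{\bf C}}
\def\Z{{\bf Z}}
\def\Q{{\bf Q}}
\def\RP{{\bf RP}}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}

\begin{document}
\maketitle

\begin{abstract}
We prove that every thin subgroup of $\SL(n,\Z)$ has at most $T^{n^2/2+o(1)}$ elements of norm at most $T$, whereas a subgroup of finite index has on the order of $T^{n^2-n}$. More precisely, the spherical spectrum of every thin subgroup satisfies the Jacquet--Shalika bound for cusp forms.
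\end{abstract}

\section{Introduction.}

A subgroup of a lattice in a semi-simple Lie group is called {\em thin} when it is Zariski dense in the Lie group but of infinite index in the lattice (see Sarnak \cite{Sa}). Free examples are plentiful, and much effort has gone into building larger ones. Ballas and Long \cite{BL} found thin subgroups commensurable with the figure-eight knot group in infinitely many lattices of $\SL(4,\R)$; for recent examples in $\SL(n,\Z)$ see \cite{ADLM,Lee}. These constructions leave open a basic question: how large can a thin group be?

In this paper we show that a thin subgroup of $\SL(n,\Z)$ is never much larger than the square root of the lattice, and that this proportion is the right one. No assumption is made on the subgroup beyond thinness; it need not be finitely generated.

We first recall what is known. For an invertible real matrix $g$, let $t(g)=(t_1\geq\dots\geq t_n)$ be the logarithms of its singular values, and put $\|g\|^2=\tr (gg^T)$. Define
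$$\rho(t)=\frac12\sum_{i<j}(t_i-t_j),\qquad \Theta(t)=\frac12\sum_{i\leq n/2}(t_i-t_{n+1-i}).$$
The set of $g\in\SL(n,\R)$ with $t(g)$ near $t$ has volume comparable to $e^{2\rho(t)}$, and the number of elements of $\SL(n,\Z)$ of norm at most $T$ is asymptotic to $cT^{n^2-n}$ \cite{DRS}. For $n\geq3$, property (T) forces a discrete group of infinite covolume to grow more slowly (Leuzinger \cite{Leu}, Quint \cite{Qu}). The strongest general bound we know of comes from Quint's argument and the decay estimates of Oh \cite{Oh}, see \cite{LO}: the exponential growth rate in the direction $t$ is at most $2\rho(t)-\Theta(t)$. For norm balls this gives the exponent $n^2-3n/2$, so the proportion saved tends to zero with $n$.

Our main result replaces $2\rho-\Theta$ by $\rho+\Theta$.

\begin{theorem}\label{main}
For each $n\geq 3$ there are constants $C$ and $d$, depending only on $n$, with the following property. If $H$ is a thin subgroup of $\SL(n,\Z)$, then for all $t_1\geq\dots\geq t_n$ with sum zero,
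$$\#\{h\in H \;|\; |t(h)-t|_\infty\leq 1\}\;\leq\; C(1+|t|_\infty)^d\, e^{\rho(t)+\Theta(t)},$$
and for all $T\geq 3$,
$$\#\{h\in H\;|\; \|h\|\leq T\}\;\leq\; C\,T^{n^2/2}(\log T)^d .$$
\end{theorem}

The exponents agree with the earlier ones when $n=3$ and improve on them for every $n\geq4$. In $\SL(4,\Z)$, where the lattice has exponent $12$, the bound falls from $10$ to $8$. Since the constants do not depend on $H$, the theorem is also a test for arithmeticity: a Zariski dense subgroup which violates the inequality for a single $T$ has finite index.

Theorem \ref{main} is deduced from a statement about the spectrum. Spherical representations of $\SL(n,\R)$ are indexed by parameters $\lambda\in\C^n$, recalled in \S\ref{spectrum}. The tempered ones have $\Re\lambda=0$, and the trivial one has $\lambda_1=(n-1)/2$. Let $\Xi$ be the Harish-Chandra function.

\begin{theorem}\label{spectral}
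Let $H$ be a thin subgroup of $\SL(n,\Z)$, $n\geq3$. Then every parameter $\lambda$ in the spherical spectrum of $L^2(\SL(n,\R)/H)$ satisfies
$$|\Re\lambda_j|\leq \tfrac12\qquad(1\leq j\leq n).$$
Consequently $|\langle gF,F'\rangle|\leq \Xi(g)\,e^{\Theta(t(g))}$ for all $g\in\SL(n,\R)$ and all $\SO(n)$-invariant unit vectors $F,F'$.
\end{theorem}

This is the bound of Jacquet and Shalika \cite{JS} for cusp forms on $\GL(n)$, here with a non-strict inequality. It shows that thin groups are nearly tempered: their matrix coefficients lie in $L^{p+\epsilon}$ with $p=2+O(1/n)$, where property (T) gives $p=2(n-1)$. For the general relation between growth and temperedness see \cite{EO,LWW}. The theorem contrasts with the Zariski dense discrete subgroups of $\SO(n,2)$ of nearly optimal growth found by Fr\k{a}czyk and Oh \cite{FO}.

To see that the square root cannot be improved, it is convenient to count by {\em height}. Put
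$$\hgt(h)=\det(1+hh^T)^{1/2},\qquad Z_H(\beta)=\sum_{h\in H}\hgt(h)^{-\beta},$$
and let $\beta(H)$ be the abscissa of convergence of $Z_H$. For a lattice $\beta(H)=2n-2$, and the bound from property (T) is $2n-3$.

\begin{theorem}\label{height}
Every thin subgroup $H$ of $\SL(n,\Z)$, $n\geq 3$, has $\beta(H)\leq n$. For every $n\geq4$ there is a finitely generated thin subgroup with $\beta(H)\geq n-3$.
\end{theorem}

The plan of the paper is as follows. The proof is an induction on $n$, passing from $H$ to the linear part of the stabilizer of an integer vector. This step works provided the vector is not the center of a transvection in $H$. In \S\ref{transvections} we determine what happens when no such vector exists, and connect this with an arithmeticity criterion of Venkataramana \cite{Ve}. The inductive step is carried out in \S\ref{gaussian}. It combines the Cauchy--Schwarz inequality with Gaussian integrals; the unfolding is modelled on the Rankin--Selberg method of \cite{JS}, and the kernel is that of Godement and Jacquet \cite{GJ}.

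In \S\ref{spectrum} we convert the convergence of $Z_H$ into Theorems \ref{spectral} and \ref{main}. The large thin groups of Theorem \ref{height} are built in \S\ref{projective} using convex projective geometry. The integral formulas we need are collected in Appendix \ref{integrals}.

\section{Constructing transvections.}\label{transvections}

Let $V=\Q^n$, regarded as column vectors. For nonzero $v\in V$ and $f\in V^*$ with $f(v)=0$, let $T(v,f)$ be the map $x\mapsto x+f(x)v$. When $f\neq0$ this is a {\em transvection with center $v$}. Given $H<\SL(n,\Z)$, set
$$A(v)=\{f\in V^*\;|\; f(v)=0 \text{ and } T(v,mf)\in H \text{ for some integer } m\neq0\}.$$
Since $T(v,f)T(v,f')=T(v,f+f')$, this is a subspace of $V^*$. It depends only on the line through $v$, and $A(hv)=A(v)h^{-1}$ for $h\in H$. We say that $H$ {\em contains a plane of transvections} if $\dim A(v)\geq2$ for some $v$, either for $H$ or for the group $H^T$ of transposes.

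\begin{lemma}\label{commutator}
If $f\in A(v)$ and $f'\in A(v')$ satisfy $f(v')=0$ and $f'(v)\neq0$, then $f\in A(v')$.
\end{lemma}
\noindent{\bf Proof.}
After scaling, $T(v,f)=1+X$ and $T(v',f')=1+X'$ lie in $H$. We have $X^2=X'^2=XX'=0$, so
$$(1+X')(1+X)(1-X')(1-X)=1+X'X=T(v',f'(v)f).\eqno\qedsymbol$$

The following is a case of the results of \cite{Ve}. We include the short proof.

\begin{theorem}[Venkataramana]\label{plane}
A Zariski dense subgroup $H$ of $\SL(n,\Z)$, $n\geq3$, which contains a plane of transvections has finite index.
\end{theorem}
\noindent{\bf Proof.}
Transposing if necessary, we have $r=\dim A(v)\geq 2$ for some $v$. We claim that $r=n-1$. Suppose instead that $r\leq n-2$, and consider two conditions on $h$:
\begin{itemize}
\item some $f\in A(v)$ has $f(hv)\neq0$;
\item $\dim\big(A(v)\cap A(v)h^{-1}\big)\leq r-2$.
\end{itemize}
Each defines a nonempty Zariski open subset of $\SL(n)$, the second because $\max(0,2r-n)\leq r-2$. So both hold for some $h\in H$. By Lemma \ref{commutator} and the first condition, every element of $A(hv)$ vanishing at $v$ lies in $A(v)$. Such elements form a space of dimension at least $r-1$, which contradicts the second condition.

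Now choose $h_1,\dots,h_n\in H$ so that the vectors $h_iv$ form a basis of $V$. Each $A(h_iv)$ is the full annihilator of $h_iv$. Written in this basis, $H$ therefore contains the elementary matrices $e_{ij}(m)$ for all $i\neq j$ and some $m\neq0$. By a theorem of Tits \cite{Ti}, for $n\geq3$ these generate a subgroup of finite index in $\SL(n,\Z)$. Since a rational change of basis preserves the commensurability class of $\SL(n,\Z)$, the result follows. \qed\\

Planes of transvections are not well suited to our induction, because a lift of a transvection to a higher dimension need not be a transvection. We use instead a configuration modelled on $\SL(2,\Z)\ltimes\Z^2$. Say that $B<\SL(n,\Z)$ is of {\em affine type} if
\begin{itemize}
\item the $B$-module $V$ has one composition factor $E$ of dimension two, on which $B$ acts as a Zariski dense subgroup of $\SL(E)$, and all its other composition factors are trivial;
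\item $B$ has a normal subgroup $\Pi\cong\Z^2$ consisting of unipotent elements, and $\Pi\otimes\Q$, with the conjugation action, is isomorphic to $E$.
\end{itemize}

\begin{lemma}\label{affine}
A group of affine type contains a plane of transvections.
\end{lemma}
\noindent{\bf Proof.}
The Zariski closure ${\bf B}$ of $B$ maps onto $\SL(E)$ with unipotent kernel. By the Levi decomposition \cite{Mo}, it has a subgroup ${\bf L}$, defined over $\Q$, which maps isomorphically onto $\SL(E)$. As an ${\bf L}$-module, $V=E\oplus W$ with $W$ trivial.

The logarithms of the elements of $\Pi$ span a two-dimensional space of commuting endomorphisms of $V$. By hypothesis this space is the image of a $B$-equivariant linear map $e\mapsto X_e$ from $E$. By Zariski density the map is also ${\bf L}$-equivariant. In
$$\End(V)=\End(E)\oplus\Hom(E,W)\oplus\Hom(W,E)\oplus\End(W)$$
only the two middle summands contain copies of $E$. Let $\omega$ be an area form on $E$. By Schur's lemma there are $u\in W$ and $\phi\in W^*$ such that
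$$X_e(e'+w)=\omega(e,e')\,u+\phi(w)\,e\qquad(e'\in E,\ w\in W).$$
Hence $0=[X_e,X_{e'}]\,w=2\omega(e,e')\phi(w)\,u$ for all $e,e',w$, so that $\phi=0$ or $u=0$. In the first case the nontrivial elements of $\Pi$ are transvections with common center $u$. In the second case their transposes are transvections with a common center. \qed\\

We can now describe the groups for which the induction cannot proceed.

\begin{lemma}\label{everypoint}
Let $H<\SL(n,\Z)$, $n\geq2$, and suppose that $A(v)\neq0$ for every nonzero $v\in V$. Then either $H$ preserves a nondegenerate alternating form up to sign, or $H$ has a subgroup of affine type.
\end{lemma}
\noindent{\bf Proof.}
The first alternative always holds when $n=2$, so let $n\geq3$. There are two cases.

\medskip
{\em Case 1: every $A(v)$ has dimension one.} Write $v^\perp$ for the hyperplane on which $A(v)$ vanishes; it contains $v$. If $v'\in v^\perp$ and $v\notin v'^\perp$, then Lemma \ref{commutator} gives two independent elements of $A(v')$. Therefore
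$$v'\in v^\perp\iff v\in v'^\perp .$$
It follows that if a nonzero vector $r$ lies in the span of $p$ and $q$, then $r^\perp\supset p^\perp\cap q^\perp$; equivalently, $A(r)\subset A(p)+A(q)$.

The map $[v]\mapsto A(v)$ from ${\bf P}(V)$ to ${\bf P}(V^*)$ is injective. For suppose that $p,q$ are independent and $p^\perp=q^\perp=Y$. Then $r^\perp=Y$ for every nonzero $r$ in their span. Given $z\notin Y$, the hyperplane $z^\perp$ contains such an $r$, and so $z\in r^\perp=Y$, a contradiction. The map is also surjective: the hyperplane spanned by $p_1,\dots,p_{n-1}$ equals $r^\perp$ for any nonzero $r\in\bigcap p_i^\perp$.

We thus have a bijection between projective spaces of the same dimension, at least two, which carries collinear points to collinear points. By the fundamental theorem of projective geometry \cite[Thm 2.26]{Ar}, it is induced by a linear isomorphism $V\to V^*$. The corresponding bilinear form is nondegenerate, and it is alternating since $v\in v^\perp$. Every $h\in H$ commutes with the bijection, so multiplies the form by a rational scalar. This scalar is $\pm1$ because $\det h=1$.

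\medskip
{\em Case 2: some $F=A(p)$ has dimension at least two.} Let $F^0\subset V$ be the common kernel of $F$; note that $p\in F^0$. We claim that for each $q\notin F^0$ there is a nonzero $g_q\in A(q)\cap F$. Take any nonzero $g\in A(q)$. If $g(p)=0$, apply Lemma \ref{commutator} to $g$ and some $f\in F$ with $f(q)\neq0$; this gives $g\in F$. If $g(p)\neq0$, choose a nonzero $f\in F$ with $f(q)=0$; the same lemma gives $f\in A(q)$. This proves the claim.

Let $q_1,\dots,q_r$ project to a basis of $V/F^0$, and choose $q'$ outside all the hyperplanes $\ker g_{q_i}$. In particular $q'\notin F^0$. The nonzero functional $g'=g_{q'}$ belongs to $F$, so it fails to vanish at some $q=q_i$. With $g=g_q$ we then have
$$g(q)=g'(q')=0,\qquad g(q')\neq0,\qquad g'(q)\neq0 .$$
Scale $g$ and $g'$ so that $T(q,g)$, $T(q',g')$, $T(p,g)$ and $T(p,g')$ all lie in $H$, and let $B$ be the group they generate.

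This group fixes $W=\ker g\cap\ker g'$ pointwise, and $p\in W$. On the plane $E=V/W$ the last two generators act trivially, while the first two act as unipotents with different fixed lines. So the image of $B$ is Zariski dense in $\SL(E)$. The elements of $B$ of the form $T(p,f)$, with $f$ in the span of $g$ and $g'$, form a normal subgroup $\Pi\cong\Z^2$, and $\Pi\otimes\Q\cong E^*\cong E$. Thus $B$ is of affine type. \qed

\section{Gaussian considerations: $Z_H$ converges.}\label{gaussian}

The aim of this section is the following theorem.

\begin{theorem}\label{converges}
If $H<\SL(n,\Z)$ has no subgroup of affine type, then $Z_H(\beta)<\infty$ for all $\beta>n$.
\end{theorem}

By Lemma \ref{affine} and Theorem \ref{plane}, the hypothesis holds for every thin subgroup when $n\ge 3$. So the first half of Theorem \ref{height} will follow.

Note that $\hgt(h)$ is comparable to $\exp\sum_i\max(t_i(h),0)$, and that
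\begin{equation}\label{lipschitz}
|t(xhy)-t(h)|_\infty\leq |t(x)|_\infty+|t(y)|_\infty .
\end{equation}
Hence the convergence of $Z_H(\beta)$ is unaffected by conjugating $H$ in $\GL(n,\R)$, or by passing to a subgroup of finite index.

Let $G=\GL^+(n,\R)$ be the group of matrices of positive determinant, with Haar measure $dy$. Put $\Phi(y)=e^{-\pi\|y\|^2}$, and consider the function on $G/H$ given by
$$E_\beta(y)=(\det y)^{\beta/2}\sum_{h\in H}\Phi(yh).$$
For $\beta>n-1$, unfolding and formula \eqref{gauss} give
\begin{equation}\label{norm}
\int_{G/H}E_\beta^2\,dy=\sum_{h\in H}\int_G e^{-\pi\tr (y(1+hh^T)y^T)}(\det y)^\beta\,dy=c_n(\beta)\,Z_H(\beta).
\end{equation}
All terms are positive, so this holds whether or not the two sides are finite.

Let $H'$ be the stabilizer in $H$ of the first basis vector $e_1$. Its elements have the form
$$h'=\begin{pmatrix}1&c\\0&\gamma\end{pmatrix},\qquad \gamma\in\SL(n-1,\Z),$$
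where $c$ is a row vector. Let $\Lambda$ be the group of all the $\gamma$ which occur. The kernel of $H'\to\Lambda$ consists of the maps $T(e_1,f)$ in $H$, so it is trivial precisely when $A(e_1)=0$.

\begin{lemma}\label{step}
Suppose that $n\geq2$ and $A(e_1)=0$. Then for every $\beta>n$,
$$Z_H(\beta)\leq C(n,\beta)\,Z_\Lambda(\beta-1).$$
\end{lemma}
\noindent{\bf Proof.}
Write $\Phi(y)=w(y)\Phi'(y)$, where $w(y)=e^{-\pi|ye_1|^2}$ is the contribution of the first column and $\Phi'$ is that of the remaining columns. The function $w$ is right $H'$-invariant, so
$$E_\beta(y)=\sum_{\delta\in H/H'}w(y\delta)\,E'(y\delta),\qquad\text{where}\quad E'(y)=(\det y)^{\beta/2}\sum_{h'\in H'}\Phi'(yh').$$
The vectors $\delta e_1$ are distinct elements of $\Z^n$. Therefore $\sum_\delta w(y\delta)$ is at most the $H$-invariant function
$$\theta_n(y)=\sum_{v\in\Z^n}e^{-\pi|yv|^2}.$$
By the Cauchy--Schwarz inequality,
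$$E_\beta(y)^2\leq\theta_n(y)\sum_{\delta\in H/H'}w(y\delta)\,E'(y\delta)^2 .$$
Integrating over $G/H$ and unfolding twice, we obtain
\begin{equation}\label{unfolded}
c_n(\beta)Z_H(\beta)\leq\sum_{h'\in H'}\int_G\theta_n(y)\,w(y)\,\Phi'(y)\,\Phi'(yh')\,(\det y)^\beta\,dy .
\end{equation}

Fix $h'$, with blocks $c$ and $\gamma$. The integrand is left $\SO(n)$-invariant, so we may use the coordinates
$$y=\begin{pmatrix}a&x\\0&g\end{pmatrix},\qquad yh'=\begin{pmatrix}a&ac+x\gamma\\0&g\gamma\end{pmatrix}.$$
By \eqref{haar} the measure is a constant multiple of $(\det g)^{-1}\,\frac{da}{a}\,dx\,dg$, and by \eqref{theta}
$$\theta_n(y)\leq(1+a^{-1})\,(\det g)^{-1}(1+\|g\|)^{n-1}.$$
We now integrate in each variable separately.

Completing the square in $x$ shows that, whatever the values of $a$ and $c$,
$$\int_{\R^{n-1}}e^{-\pi|x|^2-\pi|ac+x\gamma|^2}\,dx\leq\det(1+\gamma\gamma^T)^{-1/2}=\hgt(\gamma)^{-1}.$$
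The integral in $a$ is then $\int_0^\infty(1+a^{-1})\,a^{\beta}e^{-\pi a^2}\,\frac{da}{a}$, which is finite. Finally, since $(1+\|g\|)^{n-1}\leq Ce^{\pi\|g\|^2/2}$, the integral in $g$ is at most
$$C\int_{\GL^+(n-1,\R)}e^{-\frac{\pi}{2}\tr(g(1+\gamma\gamma^T)g^T)}\,(\det g)^{\beta-2}\,dg=C'\,\hgt(\gamma)^{-(\beta-2)} .$$
Here we used \eqref{gauss} in dimension $n-1$, which applies because $\beta-2>n-2$.

So the term of $h'$ in \eqref{unfolded} is at most a constant times $\hgt(\gamma)^{-(\beta-1)}$. As $A(e_1)=0$, each $\gamma\in\Lambda$ arises from exactly one $h'$. \qed

\begin{lemma}\label{symplectic}
If $H<\SL(n,\Z)$ preserves a nondegenerate alternating form up to sign, then $Z_H(\beta)<\infty$ for all $\beta>n$.
\end{lemma}
\noindent{\bf Proof.}
After conjugating and passing to a subgroup of index at most two, $H$ is a discrete subgroup of the standard group $\Sp(2m,\R)$, where $n=2m$. By \eqref{lipschitz} and discreteness, $Z_H(\beta)$ is at most a constant times the integral of $\hgt^{-\beta}$ over $\Sp(2m,\R)$. In the Cartan coordinates $t_1\geq\dots\geq t_m\geq0$ of this group, the height is comparable to $\exp\sum t_i$. The density of Haar measure is at most a constant times
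$$\exp\sum_{i=1}^m 2(m-i+1)t_i\leq\exp\Big(n\sum_{i=1}^m t_i\Big).$$
So the integral converges for $\beta>n$. \qed\\

\noindent{\bf Proof of Theorem \ref{converges}.}
We use induction on $n$, the case $n=1$ being trivial. If $A(v)\neq0$ for all nonzero $v$, then Lemmas \ref{everypoint} and \ref{symplectic} give the result.

Otherwise $A(v)=0$ for some primitive $v\in\Z^n$, and after conjugating in $\SL(n,\Z)$ we may take $v=e_1$. Then $H'\to\Lambda$ is an isomorphism. Suppose that $\Lambda$ had a subgroup $B$ of affine type, and let $\widetilde B\cong B$ be its preimage in $H'$. The composition factors of $\Q^n$ under $\widetilde B$ are those of $\Q^{n-1}$ under $B$, together with the trivial module $\Q e_1$. The preimage of $\Pi$ is normal and unipotent, and carries the same conjugation action. So $\widetilde B$ would be of affine type, contrary to hypothesis.

Thus the inductive hypothesis applies to $\Lambda$, and $Z_\Lambda(\beta-1)<\infty$ for $\beta>n$. Lemma \ref{step} completes the proof. \qed

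\section{The spectrum.}\label{spectrum}

We keep $G=\GL^+(n,\R)=\SL(n,\R)\times\R_{>0}$ and put $K=\SO(n)$. We begin with the facts about spherical functions that will be needed; see \cite[Ch.\ 1, 3, 4]{GV}.

Write $y\in G$ as $\kappa b$, with $\kappa\in K$ and $b$ upper triangular with positive diagonal entries $a_1(y),\dots,a_n(y)$. For $\lambda\in\C^n$ define
$$\varphi_\lambda(g)=\int_K\prod_{j=1}^n a_j(g\kappa)^{\lambda_j-\frac{n+1}{2}+j}\,d\kappa ,\qquad \Xi=\varphi_0 .$$
These are all the spherical functions of $(G,K)$, and $\varphi_\lambda$ determines $\lambda$ up to permutation. If $\varphi_\lambda$ is positive definite, then $-\overline\lambda$ is a permutation of $\lambda$. For a suitable $d_0=d_0(n)$ one has Harish-Chandra's estimate
\begin{equation}\label{xi}
\Xi(g)\leq C(1+|t(g)|_\infty)^{d_0}\,e^{-\rho(t(g))}.
\end{equation}
By Weyl's inequalities, the vector $(\log a_j(g\kappa))_j$ lies in the convex hull of the permutations of $t(g)$. So if the $\lambda_j$ are listed in order of decreasing real part, then
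\begin{equation}\label{convex}
|\varphi_\lambda(g)|\leq\Xi(g)\,\exp\sum_j t_j(g)\Re\lambda_j .
\end{equation}

Let $G$ act on $L^2(G/H)$ by left translation, and let $\mathcal H$ be the space of $K$-invariant vectors. There is a projection-valued measure $P$ on $\mathcal H$, carried by the parameters of positive definite spherical functions, such that
\begin{equation}\label{bochner}
\langle gF,F'\rangle=\int\varphi_\lambda(g)\,d\langle P(\lambda)F,F'\rangle\qquad(F,F'\in\mathcal H).
\end{equation}
A bi-$K$-invariant function $\psi\in L^1(G)$ acts on $\mathcal H$ as the spectral multiplier $\lambda\mapsto\int_G\psi\,\varphi_\lambda$. The support of $P$ is the {\em spherical spectrum}. Since $L^2(G/H)=L^2(\SL(n,\R)/H)\otimes L^2(\R_{>0})$, the spectra for $G$ and for $\SL(n,\R)$ differ only by adding imaginary multiples of $(1,\dots,1)$.

\begin{theorem}\label{poles}
Let $H<\SL(n,\Z)$, and suppose that $Z_H(\beta)<\infty$ for all $\beta>n$. Then every $\lambda$ in the spherical spectrum satisfies $|\Re\lambda_j|\leq\frac12$ for all $j$.
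\end{theorem}
\noindent{\bf Proof.}
For $s\in\C$ put $\Phi_s(g)=\Phi(g)(\det g)^{s+(n-1)/2}$. When $\Re s$ is large, $\Phi_s$ is integrable, and by \eqref{gamma} its spherical transform is
$$L(s,\lambda)=c\prod_{j=1}^n\pi^{-(s+\lambda_j)/2}\,\Gamma\Big(\frac{s+\lambda_j}{2}\Big),\qquad c>0.$$
We will show that $L(s,\lambda)$ has no pole with $\Re s>\frac12$.

Let $F(y)=\sum_{h\in H}\phi(yh)$, where $\phi$ is a continuous, compactly supported, left $K$-invariant function on $G$. Such vectors are dense in $\mathcal H$. Define
$$F_s(y)=\int_G\Phi_s(g)F(g^{-1}y)\,dg=\sum_{h\in H}\int_G\Phi_s(yhz^{-1})\,\phi(z)\,dz .$$
On the support of $\phi$ the determinant of $z$ is bounded above and below, and there is an $\epsilon>0$ such that $\|yhz^{-1}\|\geq\epsilon\|yh\|$. Hence the last expression is dominated by
$$C\,E_\beta(\epsilon y),\qquad\beta=2\Re s+n-1,$$
with $C$ locally bounded in $s$. By \eqref{norm} this function is square integrable when $\Re s>\frac12$. Moreover $E_\beta\leq E_{\beta_1}+E_{\beta_2}$ whenever $\beta_1\leq\beta\leq\beta_2$. By dominated convergence, $s\mapsto F_s$ is a holomorphic map from the half-plane $\Re s>\frac12$ to $\mathcal H$.

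Fix a bounded Borel set $S$ of parameters. The function $1/L(s,\lambda)$ is entire in $s$, and it is bounded for $\lambda\in S$, locally uniformly in $s$. Regarding it as a spectral multiplier, we have
$$P(S)F=L(s,\cdot)^{-1}\,P(S)F_s$$
for $\Re s$ large. By analytic continuation this holds for all $\Re s>\frac12$. Writing $\mu$ for the positive measure $\langle P(\cdot)F,F\rangle$, it follows that
$$\int_S|L(s,\lambda)|^2\,d\mu(\lambda)\leq\|F_s\|^2\qquad(\Re s>\tfrac12).$$

Integrate this inequality, with respect to area, over a closed disc in the half-plane. The result is finite, so for $\mu$-almost every $\lambda\in S$ the function $|L(\cdot,\lambda)|^2$ is integrable over the disc. A meromorphic function is not square integrable near a pole. Using countably many discs and sets $S$, we conclude that for $\mu$-almost every $\lambda$ there is no pole with $\Re s>\frac12$.

Now $L(s,\lambda)$ has a pole at each point $s=-\lambda_j$, so $\Re\lambda_j\geq-\frac12$ for $\mu$-almost every $\lambda$. This is a closed condition and the vectors $F$ are dense, so it holds on the whole support of $P$. The upper bound follows because $-\overline\lambda$ is a permutation of $\lambda$. \qed\\

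\noindent{\bf Proof of Theorem \ref{spectral}.}
A thin group has no subgroup of affine type, so Theorems \ref{converges} and \ref{poles} give the bound on $\Re\lambda$. With the real parts in decreasing order we have $\Re\lambda_{n+1-j}=-\Re\lambda_j$. Therefore
$$\sum_jt_j\Re\lambda_j=\sum_{j\leq n/2}(t_j-t_{n+1-j})\Re\lambda_j\leq\Theta(t).$$
By \eqref{convex} and \eqref{bochner},
\begin{equation}\label{decay}
|\langle gF,F'\rangle|\leq\Xi(g)\,e^{\Theta(t(g))}\,\|F\|\,\|F'\|\qquad(F,F'\in\mathcal H,\ g\in G).
\end{equation}
The statement for $\SL(n,\R)$ follows by tensoring with a unit vector of $L^2(\R_{>0})$. \qed\\

\noindent{\bf Proof of Theorem \ref{main}.}
Let $\Omega=\{g\in G\;|\;|t(g)|_\infty\leq1\}$ and $F(y)=\sum_{h\in H}1_\Omega(yh)$. Then $F\in\mathcal H$, and
$$\|F\|^2=\sum_{h\in H}\vol(\Omega\cap\Omega h^{-1})\leq\vol(\Omega)\cdot\#\big(\SL(n,\Z)\cap\Omega^2\big),$$
which depends only on $n$. Given $t$, let $D=\{g\in G\;|\;|t(g)-t|_\infty\leq3\}$. By \eqref{lipschitz},
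\begin{align*}
\int_D\langle gF,F\rangle\,dg&=\sum_{h\in H}\int_\Omega\int_\Omega1_D(yhz^{-1})\,dy\,dz\\
&\geq\vol(\Omega)^2\cdot\#\{h\in H\;|\;|t(h)-t|_\infty\leq1\}.
\end{align*}
On the other hand $\vol(D)\leq Ce^{2\rho(t)}$. By \eqref{decay} and \eqref{xi}, the left side is thus at most $C(1+|t|_\infty)^{d_0}e^{\rho(t)+\Theta(t)}$. This is the first inequality.

For the second, write $\rho(t)+\Theta(t)=\sum c_it_i$. The coefficients have sum zero, and the least of them is $c_n=-n/2$. If $\|h\|\leq T$, then $t=t(h)$ satisfies $t_i\leq\log T$ for all $i$ and $\sum t_i=0$. Hence
$$\rho(t)+\Theta(t)=\sum_i(c_i-c_n)\,t_i\leq\frac{n^2}{2}\log T .$$
Also $|t|_\infty\leq n\log T$. So the possible values of $t$ are covered by $O((\log T)^{n-1})$ unit cubes centered at such values, and we may sum the first inequality over these cubes. \qed\\

We record two further consequences. Give $X=\SO(n)\backslash\SL(n,\R)$ the invariant metric in which $g$ moves the base point a distance $(\sum t_i(g)^2)^{1/2}$. The bottom of the spectrum of the Laplacian on $X$ itself is then $n(n^2-1)/12$.

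\begin{corollary}
Let $H$ be a thin subgroup of $\SL(n,\Z)$, $n\geq 3$, and let $m=\lceil n/2\rceil$.
\begin{enumerate}
\item The matrix coefficients of compactly supported continuous functions on $\SL(n,\R)/H$ lie in $L^p(\SL(n,\R))$ for every $p>2m/(m-1)$.
\item The bottom of the spectrum of the Laplacian on $X/H$ is at least
$$\frac{n(n^2-1)}{12}-\frac n4 .$$
\end{enumerate}
\end{corollary}
\noindent{\bf Proof.}
For $t=(1,\dots,1,0,\dots,0)$ with $j$ ones, $\rho(t)=j(n-j)/2$ and $\Theta(t)=\min(j,n-j)/2$. By linearity, $\Theta\leq\rho/m$ on all decreasing vectors. A compactly supported continuous function is dominated by a $K$-invariant one. So the first statement follows from Theorem \ref{spectral} and \eqref{xi}, since the density of Haar measure is $O(e^{2\rho})$.

For the second, normalize $\sum\lambda_j=0$. The Laplace eigenvalue attached to $\lambda$ is the real number $n(n^2-1)/12-\sum\lambda_j^2$, and $\Re\sum\lambda_j^2\leq\sum(\Re\lambda_j)^2\leq n/4$. \qed

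\section{Projective considerations: large thin groups.}\label{projective}

It remains to prove the second half of Theorem \ref{height}. We use a combination theorem from convex projective geometry. Suppose that a discrete group $\Delta$ preserves a properly convex open set $\Omega\subset\RP^{n-1}$. Its {\em convex core} is the intersection of $\Omega$ with the closed convex hull of all the accumulation points in $\partial\Omega$ of $\Delta$-orbits in $\Omega$.

\begin{theorem}[{Danciger--Gu\'eritaud--Kassel \cite[Thm 1.6]{DGK}}]\label{combination}
For $i=0,1$, let $\Delta_i$ be a discrete subgroup of $\PGL(n,\R)$ preserving a nonempty properly convex open set $\Omega_i$, with convex core different from $\Omega_i$. Then any lattice of $\PGL(n,\R)$ contains an element $g$ such that the natural map $\Delta_0*g\Delta_1g^{-1}\to\PGL(n,\R)$ is discrete and faithful.
\end{theorem}

\noindent{\bf Proof of Theorem \ref{height}.}
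The upper bound was established in \S\ref{gaussian}. Let $n\geq4$.

Take $\Delta_0$ to be a torsion-free subgroup of finite index in the group of integer points of $\SO_0(n-2,1)$, embedded in $\SL(n,\Z)$ so as to fix the first coordinate vector. It preserves the Klein model of hyperbolic $(n-1)$-space, and its convex core lies in a hyperplane. An element which moves the base point a distance $r$ has singular values $e^r,1,\dots,1,e^{-r}$, and so has height comparable to $e^r$. A lattice acting on hyperbolic $(n-2)$-space has critical exponent $n-3$. Therefore $\beta(\Delta_0)=n-3$.

Next choose a totally real field of degree $n$ whose Galois closure has group $S_n$, and a totally positive unit $u\neq1$ in it. Multiplication by $u$ on the ring of integers defines $\gamma\in\SL(n,\Z)$ with distinct positive eigenvalues. The group $\Delta_1=\langle\gamma\rangle$ preserves an open simplex, and its orbits there accumulate only at two vertices. Since $S_n$ acts irreducibly on the rational character space of the norm one torus, $\Delta_1$ is Zariski dense in this maximal torus of $\SL(n)$.

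Applying Theorem \ref{combination} with the lattice $\PGL(n,\Z)$ gives a finitely generated subgroup $H=\Delta_0*g\Delta_1g^{-1}$ of $\SL(n,\Z)$ with $\beta(H)\geq n-3$. The Lie algebra of its Zariski closure is defined over $\Q$ and contains that of the conjugated torus. It is thus the sum of the latter and a Galois-stable set of root spaces. This set is nonempty because $H$ is not virtually abelian, and $S_n$ permutes the roots transitively. So $H$ is Zariski dense.

Finally, $H$ maps onto $\Z$, which by property (T) no subgroup of finite index in $\SL(n,\Z)$ can do. As in \cite{BL}, this shows that $H$ is thin. \qed\\

\noindent{\bf Remark.}
The proofs of the upper bounds use thinness only to exclude a plane of transvections. They therefore hold for every subgroup of $\SL(n,\Z)$ without such a plane. In that generality they are sharp: for even $n$ the group $\Sp(n,\Z)$ has no such plane, and its abscissa is exactly $n$. For thin groups we do not know where in $[n-3,n]$ the supremum of $\beta(H)$ lies, nor whether the exponent $n^2/2$ for norm balls is optimal. The argument also relies on $H$ preserving a lattice in $\R^n$. It does not apply to the unitary lattices of \cite{BL} or to cocompact lattices, and whether their thin subgroups obey similar bounds is left open here.

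\appendix
\section{The integrals}\label{integrals}

On $\GL^+(m,\R)$ we use the Haar measure $dy=(\det y)^{-m}\prod dy_{ij}$. Let $\psi$ be a left $\SO(m)$-invariant function, $m\geq2$. Using polar coordinates for the first column and rotating the other columns accordingly, one finds
\begin{equation}\label{haar}
\int\psi(y)\,dy=c\int\psi\begin{pmatrix}a&x\\0&g\end{pmatrix}(\det g)^{-1}\,\frac{da}{a}\,dx\,dg .
\end{equation}
Here $a>0$, $x\in\R^{m-1}$ and $g\in\GL^+(m-1,\R)$. Iterating, the measure on upper triangular matrices $b$ with diagonal entries $a_j>0$ is a constant multiple of
$$\prod_j a_j^{1-j}\,\frac{da_j}{a_j}\;\prod_{i<j}db_{ij}.$$

It follows that $c_m(\beta)=\int e^{-\pi\|y\|^2}(\det y)^\beta\,dy$ is finite for $\beta>m-1$. For a positive definite symmetric matrix $q$, the substitution $y\mapsto yq^{-1/2}$ gives
\begin{equation}\label{gauss}
\int_{\GL^+(m,\R)}e^{-\pi\tr(yqy^T)}(\det y)^\beta\,dy=c_m(\beta)\,(\det q)^{-\beta/2}.
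\end{equation}

Since $\Phi_s$ is bi-$K$-invariant, the average over $K$ in the definition of $\varphi_\lambda$ may be dropped when integrating against it. In triangular coordinates the exponent of $a_j$ is
$$\Big(s+\frac{n-1}{2}\Big)+\Big(\lambda_j-\frac{n+1}{2}+j\Big)+(1-j)=s+\lambda_j .$$
So, provided $\Re(s+\lambda_j)>0$ for all $j$,
\begin{equation}\label{gamma}
\int_G\Phi_s\,\varphi_\lambda\,dy=c\prod_{j=1}^n\pi^{-(s+\lambda_j)/2}\,\Gamma\Big(\frac{s+\lambda_j}{2}\Big).
\end{equation}

Lastly we bound the theta series. For $a>0$ and $b\in\R$, Poisson summation and comparison with an integral give
$$\sum_{j\in\Z}e^{-\pi(aj+b)^2}\leq\sum_{j\in\Z}e^{-\pi a^2j^2}\leq1+a^{-1}.$$
For $g\in\GL^+(k,\R)$, Poisson summation gives $\theta_k(g)=(\det g)^{-1}\theta_k((g^T)^{-1})$. Since $|(g^T)^{-1}v|\geq|v|/\|g\|$, the last factor is at most $(1+\|g\|)^k$. Summing first over the first coordinate of $v\in\Z^n$, we conclude that
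\begin{equation}\label{theta}
\theta_n\begin{pmatrix}a&x\\0&g\end{pmatrix}\leq(1+a^{-1})\,\theta_{n-1}(g)\leq(1+a^{-1})\,(\det g)^{-1}(1+\|g\|)^{n-1}.
\end{equation}

\end{document}
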